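\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}{Example}[section]
\theoremstyle{remark}
\newtheorem{Case}{Case}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Galois Orbits of Ribbon Graphs of Genus One]
{Ribbon Graphs of Genus One, Eisenstein Series, and Galois Orbits of Child's Drawings}
\author{Claude}
\date{Autonomous unpublished manuscript}

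\setcounter{section}{-1}
\begin{abstract}
A metric ribbon graph with integer edge lengths determines a Belyi map, so the absolute Galois group of $\Q$ permutes the integer points of the ribbon graph complex. In this article the orbits are determined for graphs of genus one with one boundary component, apart from finitely many graphs and their multiples. Two graphs with coprime edge lengths are shown to be conjugate exactly when they have the same perimeter, the same number of edges and the same number of edges of odd length. The plane trees with three leaves are classified in the same way. These results follow from an irreducibility theorem: for every large $N$, the zeros of the Eisenstein series of weight one on $Y_1(N)$ form a single Galois orbit.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this article we determine how $\Gal(\Qb/\Q)$ permutes the integer points of the ribbon graph model of the moduli space $\mathfrak{M}_{1,1}$.

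Mulase and Penkava \cite{MP} showed that Grothendieck's child's drawings are the integer points in Strebel's description of the moduli spaces of curves. A metric ribbon graph with integer edge lengths gives a curve over $\Qb$ together with a Belyi map. The central question about such drawings is which of them are Galois conjugate. An invariant can show that two drawings are not conjugate. To show that they are, one has to prove that a polynomial is irreducible, and in an infinite family its degree is usually unbounded.

The first moduli space of positive dimension already presents this difficulty. A trivalent graph of genus one with one boundary component has three edges, of lengths $a,b,c$. Suppose that $\gcd(a,b,c)=1$, and put $d=a+b+c$. We prove that, once $d$ exceeds an absolute constant, \emph{these graphs form one Galois orbit if $d$ is even, and two orbits if $d$ is odd, according as one or three of the lengths are odd}. In particular the $j$-invariant of the curve of each graph has a degree of order $d^2$, which we compute exactly, and its conjugates become equidistributed in the cell of trivalent graphs.

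The same drawings have been studied in several forms. They are double covers of the plane trees with three leaves. Pakovich \cite{Pakovich} attached torsion points of elliptic curves to these trees, and deduced lower bounds for the degrees of their fields of moduli from bounds on torsion. The trees also classify the Lam\'e equations of index one with finite dihedral monodromy, and they correspond to the zeros of Hecke's Eisenstein series of weight one; see \cite{Dahmen,LZ}. Chen, Kuo, Lin and Wang \cite{CKLW} studied these zeros as the singular points of Hitchin's algebraic solutions of the sixth Painlev\'e equation. The closest earlier work is that of Zapponi \cite{Zapponi}, who found the zeros with bad reduction at a given prime and the local Galois action on them. At level $N$ the resulting inertia orbits have fewer than $N/2$ elements, while the number of zeros is of order $N^2$. We know of no earlier proof of transitivity for infinitely many $N$.

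Our proof uses all primes at once. If the zeros split into two Galois stable sets, then the residues of suitable differentials over one of the sets are rational numbers. We show that they are too small to be nonzero, and this would disconnect the modular curve. The principle is that of the arithmetic Lefschetz theorems of Harbater, Ihara and Bost \cite{Harbater,Ihara,Bost}, and it rests on the rationality argument of Borel and Dwork. Three facts make it apply here. First, at most primes the zeros that collide are conjugate under inertia, so their residues can be summed at no cost. Second, the remaining collisions occur near a sparse set of cusps, where we can make a modular unit vanish to high order. The construction of this unit adapts the averaging over torsion points used by Elkies and by Hindry and Silverman \cite{HS}. Third, at a zero of the Eisenstein series, the isogeny that kills the torsion point has a differential almost divisible by $N$. This gains a power of $N$, which outweighs all the losses.

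In Section~\ref{sect: graphs} we pass from ribbon graphs to trees, and in Section~\ref{sect: eis} from trees to zeros of the Eisenstein series. Section~\ref{sect: conn} contains the connectedness criterion. The modular unit is constructed in Section~\ref{sect: units}, and the residues are estimated in Section~\ref{sect: local}. The main theorems are stated and proved in Section~\ref{sect: orbits}.

\section{Ribbon graphs of genus one and plane trees}\label{sect: graphs}

A metric ribbon graph $\Gamma$ is \emph{integral} if its edge lengths are positive integers. Its \emph{size} $d$ is the sum of the lengths, and it is \emph{primitive} if their greatest common divisor is $1$. We write $e\Gamma$ for the graph with all lengths multiplied by $e$. By \cite[Section~6]{MP}, an integral graph defines a curve $C(\Gamma)$ and a Belyi map of degree $2d$. The inverse image of $[0,1]$ is $\Gamma$ cut into segments of length $1/2$, and the vertices of $\Gamma$ lie over $0$. The Galois group acts on integral graphs through the coefficients of these maps. It preserves the size, the genus, the degrees of the vertices and the number of boundary components.

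There are two ribbon graphs of genus one with one boundary component and no vertex of degree less than $3$. The \emph{theta graph} $\Theta(a,b,c)$ has two vertices and three edges, whose lengths are defined up to cyclic permutation. The \emph{figure eight} has one vertex and two loops, whose lengths $a,b$ are unordered.

\begin{Def}
The \emph{tripod} $T(a,b,c)$ is the plane tree with $d=a+b+c$ edges in which three paths of lengths $a,b,c$ leave a center in counterclockwise order. Its \emph{Shabat polynomial} is the polynomial $A(t)$ of degree $d$, with critical values in $\{\pm1\}$, for which $A^{-1}([-1,1])$ is the tree and $A=1$ at the center.
\end{Def}

The polynomial $A$ is unique up to an affine change of $t$, and it can be chosen over $\Qb$. We denote the center by $t_0$ and the leaves by $t_1,t_2,t_3$. The Chebyshev polynomial of degree $e$ is denoted by $\Ch_e$.

\begin{prop}\label{prop: graphs}
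The bijection $T(a,b,c)\mapsto\Theta(a,b,c)$ commutes with the Galois action, and the number of odd lengths is a Galois invariant. For theta graphs and figure eights we have $(e\Gamma)^\sigma=e(\Gamma^\sigma)$. The primitive figure eights of a given size form one Galois orbit.
\end{prop}

\begin{proof}
Take the double cover of the $t$-line branched at $t_1,t_2,t_3,\infty$. On it, $(1-A)/2$ is a Belyi map with a single pole, whose drawing consists of two copies of the tree joined at the leaves. This is the Belyi map of $\Theta(a,b,c)$, and the construction commutes with conjugation. The number of odd lengths is the number of leaves at which $A=-1$.

A figure eight of size $d$ arises in the same way from $A=(-1)^a\Ch_d$ and the double cover branched at $\pm1$, $\cos(\pi a/d)$ and $\infty$. If it is primitive, we may assume that $a$ is odd, and hence prime to $2d$. The numbers $\cos(\pi a/d)$ with $a$ prime to $2d$ are all conjugate. Finally, for either kind of graph, passing to $e\Gamma$ replaces $A$ by $\Ch_e\circ A$, and $\Ch_e$ has rational coefficients.
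\end{proof}

\section{The Eisenstein series of weight one}\label{sect: eis}

Let $N\ge5$. We consider \emph{triples} $(E,P,\omega)$, where $E$ is an elliptic curve with origin $O$, $P$ is a point of exact order $N$, and $\omega$ is a nonzero invariant differential. A triple has a unique model
$$
y^2=4x^3-\frac{E_4}{12}\,x+\frac{E_6}{216},\qquad \omega=\frac{dx}{y},\qquad P=(X,Y),
$$
with discriminant $\Delta=(E_4^3-E_6^2)/1728$. The triples form an affine scheme over $\Q$. Its coordinate ring $\M$ is generated by $X,Y,E_4,E_6,\Delta^{-1}$, which have weights $2,3,4,6,-12$. The part of weight $0$ is the coordinate ring of the geometrically connected curve $Y_1(N)$.

\begin{Def}
Let $F_P$ be a function on $E$ with divisor $N(P)-N(O)$. The \emph{Eisenstein series} $Z\in\M$, of weight one, is defined by
\begin{equation}\label{eq: Z}
\frac1N\frac{dF_P}{F_P}=\left(\frac{y+Y}{2(x-X)}-Z\right)\omega .
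\end{equation}
We denote by $\Sigma_N\subset Y_1(N)(\Qb)$ the set of its zeros.
\end{Def}

The definition makes sense because both differentials have simple poles at $P$ and $O$ only, with residues $1$ and $-1$. It is valid over $\Z[1/6N]$.

For the local study we use three kinds of \emph{normalized triples}. Here $\ell$ is a prime, and $\C_\ell$ has the absolute value with $|\ell|=1/\ell$.
\begin{enumerate}
\item[(a)] Over $\C$: $E=\C/\Lambda$ with $\Lambda=\Z+\Z\tau$ and $\im\tau\ge3/4$, and $P=r+s\tau$ with $r,s$ rational. We put $q=e^{2\pi i\tau}$ and $z=e^{2\pi i(r+s\tau)}$.
\item[(b)] Over $\C_\ell$: $E$ has good reduction and $|\Delta|=1$.
\item[(c)] Over $\C_\ell$: $E=\C_\ell^\times/q^{\Z}$ is a Tate curve, and $P$ is the class of $z$.
\end{enumerate}
In (a) and (c), $\omega$ is the logarithmic differential of the multiplicative coordinate, $z^N=q^k$, and $s=k/N$. Since $(E,P)\cong(E,-P)$, we may assume that $0\le s\le 1/2$. Every point of $Y_1(N)$ over $\C$ or $\C_\ell$ is represented by a normalized triple.

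Writing $F_P$ as a quotient of theta functions gives the classical expansion
\begin{equation}\label{eq: expansion}
Z=s-\frac12-\sum_{n\ge0}\frac{q^nz}{1-q^nz}+\sum_{n\ge1}\frac{q^nz^{-1}}{1-q^nz^{-1}} .
\end{equation}
It is an identity of $q$-series, and so it holds in both (a) and (c).

Let $D=q\,d/dq$, with $r$ and $s$ held fixed. Then
\begin{equation}\label{eq: ode}
\begin{aligned}
DZ&=-\tfrac12Y-XZ+\tfrac1{12}E_2Z, & DE_2&=\tfrac1{12}(E_2^2-E_4),\\
DX&=2X^2-\tfrac1{36}E_4+YZ+\tfrac16E_2X, & DE_4&=\tfrac13(E_2E_4-E_6),\\
DY&=3XY+(6X^2-\tfrac1{24}E_4)Z+\tfrac14E_2Y,\quad & DE_6&=\tfrac12(E_2E_6-E_4^2).
\end{aligned}
\end{equation}
The right column is Ramanujan's system. The left column is known from the theory of Hitchin's solutions (cf.\ \cite{CKLW}). To check it, put $\partial=z\,\partial/\partial z$ and let $\vartheta$ be the odd theta function. Then
$$
Z=\partial\log\vartheta+s,\quad X=\tfrac1{12}E_2-\partial^2\log\vartheta,\quad Y=\partial X,\quad \partial Y=6X^2-\tfrac1{24}E_4,
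$$
and one applies $D=q\,\partial/\partial q+s\partial$, using the heat equation $q\,\partial\vartheta/\partial q=\frac12\partial^2\vartheta$. Since $E_2$ is transcendental over $\M$, the equations (\ref{eq: ode}) define a derivation of the polynomial ring $\M[E_2]$. At a zero of $Z$ we have $DZ=-Y/2$, which is nonzero because $2P\ne O$. Thus all the zeros are simple.

The next lemma is contained in \cite[Theorem~5.1]{Zapponi}.

\begin{lem}\label{lem: tate}
If $Z$ vanishes at a triple of kind {\rm (c)}, then $0<s<1/2$ and $|s-\frac12|=|z|=|q|^s$. In particular $|N-2k|<|2N|$ and $|2k|=|N|$.
\end{lem}

\begin{proof}
If $s=0$, then (\ref{eq: expansion}) reads
$$
Z=-\frac{1+z}{2(1-z)}\left(1-\frac{2(1-z)^2}{z}\sum_{n\ge1}\frac{q^n}{(1-q^nz)(1-q^n/z)}\right),
$$
which is nonzero since $z\ne-1$. If $s>0$, then
$$
Z=s-\frac12-\Big(z-\frac qz\Big)\sum_{n\ge0}\frac{q^n}{(1-q^nz)(1-q^{n+1}/z)},
$$
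and the sum has absolute value $1$. For $s=1/2$ this is nonzero, since $z^2\ne q$. For $s<1/2$ we have $|z-q/z|=|z|$.
\end{proof}

The following correspondence is also known \cite{Pakovich,LZ,Zapponi}. We prove the part that we need.

\begin{prop}\label{prop: trees}
Let $d\ge5$. There is a Galois equivariant injection of the set of primitive tripods with $d$ edges into $\Sigma_{2d}$ if $d$ is even, and into $\Sigma_d\sqcup\Sigma_{2d}$ if $d$ is odd.
\end{prop}

\begin{proof}
Put $R=\prod_{i=0}^3(t-t_i)$. Let $E$ be the elliptic curve with function field $\Qb(t,\sqrt R)$ and origin over $t_0$. The two points over $t=\infty$ are opposite, and we call them $\pm P$. We have $A^2-1=RS^2$, where the roots of $S$ are simple and are $t_0$ and the vertices of degree $2$. Hence $A'/S$ is a constant multiple of $t-t_0$.

The function $F=A+S\sqrt R$ satisfies $F(Q)F(-Q)=1$, $F+F^{-1}=2A$ and $F(O)=1$. For a suitable choice of $P$, its divisor is therefore $d(P)-d(-P)$. Moreover
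$$
\frac{dF}{F}=\frac{A'\,dt}{S\sqrt R}=\text{const}\cdot\frac{(t-t_0)\,dt}{\sqrt R},
$$
so $dF/F$ vanishes at $O$ and nowhere else.

Suppose that $2P$ has order $d/e$. Then $F=F_0^e$ for a function $F_0$ with $F_0(O)=1$, and $F_0(Q)F_0(-Q)=1$. So $A_0=(F_0+F_0^{-1})/2$ is a polynomial in $t$, and $A=\Ch_e\circ A_0$. At a point where $F_0\ne\pm1$, the function $t$ is a local coordinate and $dF_0\neq0$. Hence the critical values of $A_0$ lie in $\{\pm1\}$, and the tripod is obtained from the tree of $A_0$ by cutting each edge into $e$ parts. By primitivity, $e=1$.

Thus $P$ has order $N=2d$, or else $d$ is odd and $N=d$. Applying (\ref{eq: Z}) to $P$ and $-P$ shows that $dF/F$ is a nonzero multiple of $\big(Y/(x-X)-2Z\big)\omega$. Evaluation at $O$ gives $Z=0$. The construction commutes with conjugation. It is injective because $(E,\pm P)$ determines $F^{\pm1}$, and hence $A$ as a function on $E/\pm1$.
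\end{proof}

\begin{ex}
The primitive tripods with seven edges and three odd lengths are $T(1,1,5)$ and $T(1,3,3)$. They correspond to the two points of $\Sigma_7$, which are conjugate and are defined over $\Q(\sqrt{21})$ \cite[Section~7]{Zapponi}.
\end{ex}

\section{Residues and arithmetic connectedness}\label{sect: conn}

The following is an elementary form of the connectedness principle of \cite{Harbater,Ihara,Bost}.

\begin{thm}\label{thm: conn}
Let $V$ be a smooth connected affine curve over $\Q$, and $u:V\to\mathbb{A}^1$ a finite morphism. Let $\Sigma'$ be a Galois stable subset of the set $\Sigma\subset V(\Qb)$ of zeros of $u$. For a regular $1$-form $\eta$ on $V$, define the rational numbers
$$
a_n(\eta)=\sum_{\xi\in\Sigma'}\Res_\xi\frac{\eta}{u^n}.
$$
Suppose that there are positive numbers $\kappa_v$, one for each place $v$ of $\Q$ and almost all equal to $1$, such that $\prod_v\kappa_v<1$ and
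$$
\limsup_{n\to\infty}|a_n(\eta)|_v^{1/n}\le\kappa_v
$$
for all $v$ and $\eta$. Then $\Sigma'$ is empty or equal to $\Sigma$.
\end{thm}

\begin{proof}
The ring $\mathcal{O}(V)$ is free of finite rank over $\Q[u]$, and $\mathcal{O}(V)\otimes_{\Q[u]}\Q[[u]]$ is the product of the completed local rings at the zeros of $u$. Let $\varepsilon$ be its idempotent that equals $1$ on $\Sigma'$ and $0$ on the other zeros. Residues commute with traces, so for $\phi\in\mathcal{O}(V)$ we have
$$
\Tr(\varepsilon\phi)=\sum_{n\ge0}a_{n+1}(\phi\,du)\,u^n .
$$
This series is a sum of Puiseux expansions of $\phi$, so it is algebraic over $\Q(u)$. By Eisenstein's theorem, only finitely many primes occur in the denominators of its coefficients. The product formula and the hypothesis then force all but finitely many coefficients to vanish.

Thus $\Tr(\varepsilon\phi)\in\Q[u]$ for every $\phi$. The trace form is nondegenerate over $\Q(u)$, so $\varepsilon$ lies in the function field of $V$. Therefore $\varepsilon$ is $0$ or $1$.
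\end{proof}

\section{Modular units}\label{sect: units}

We shall apply Theorem~\ref{thm: conn} to a power of $Z/G$, where $G$ is a product of rational powers of homogeneous units of $\M$. Such a product has a well-defined weight, and a well-defined absolute value at every triple. In what follows, $C$ and $c$ denote positive absolute constants that may change from line to line, and $\|s\|$ is the distance from $s$ to $\Z$. We put
$$
b_\ell=\ell^{1/(\ell-1)}\quad\text{if }\ell\mid 6N,\qquad b_\ell=1\quad\text{otherwise}.
$$
For $\ell\mid6N$ we have $|6|^{-1}\le b_\ell^2$ and $|n|^{-1}\le|n!|^{-1}\le b_\ell^{n-1}$ for $n\ge1$.

Let $\lambda$ be the N\'eron function of $E$, normalized as in \cite[Chapter~VI]{Silverman2}, and let $\psi_n$ be the $n$-th division polynomial. At every place,
\begin{equation}\label{eq: mult}
\lambda(nQ)=n^2\lambda(Q)-\log|\psi_n(Q)|+\frac{n^2-1}{12}\log|\Delta| ,
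\end{equation}
and $\psi_2(P)=Y$. Let $B_2(s)$ be the periodic function equal to $s^2-s+\frac16$ on $[0,1]$. It has nonnegative Fourier coefficients, and $B_2(s)\ge\frac16-\|s\|$. The explicit formulas for $\lambda$ give, for $jP\ne O$ and the three kinds of normalized triples,
\begin{equation}\label{eq: neron}
\begin{aligned}
\text{(a)}\quad&\lambda(jP)=\pi B_2(js)\im\tau+\log^+\frac1{\dist(jP,\Lambda)}+O(1),\\
\text{(b)}\quad&0\le\lambda(jP)\le\log b_\ell,\\
\text{(c)}\quad&\lambda(jP)\ge\tfrac12B_2(js)\log|q|^{-1}.
\end{aligned}
\end{equation}
The constant in (a) is absolute. In (b), $\lambda=\frac12\log^+|x_0|$ for the $x$-coordinate $x_0$ of a minimal model, and the upper bound is the estimate for torsion in formal groups \cite[IV.6.1]{Silverman1}. Together with (\ref{eq: mult}) for $n=2$, this shows that
\begin{equation}\label{eq: XY}
|X|,|Y|\le b_\ell^C,\qquad |Y|\ge b_\ell^{-1},\qquad |E_4|,|E_6|\le1\qquad\text{in case (b)}.
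\end{equation}

For $j\not\equiv0\pmod N$, put $g_j=\Delta^{1/12}\psi_{N+1}(jP)^{-1/N(N+2)}$. This is a Siegel unit of weight $0$. By (\ref{eq: mult}) with $n=N+1$, we have $\log|g_j|=-\lambda(jP)$ at every place.

\begin{Def}
For a set $I\subset\Z/N\Z$ with $M\ge2$ elements, we define a unit of weight one by
$$
\Phi_I=\Delta^{1/12}\prod_{i,j\in I,\ i\ne j}g_{i-j}^{1/M}.
$$
\end{Def}

\begin{lem}\label{lem: Phi}
We have $|\Phi_I|\le C\sqrt M$ in case {\rm(a)}, and $|\Phi_I|\le1$ in cases {\rm(b)} and {\rm(c)}. In case {\rm(c)}, if $\|(i-j)s\|\le1/10$ for all $i,j\in I$, then $|\Phi_I|\le|q|^{(M-1)/30}$.
\end{lem}

\begin{proof}
Elkies' inequality, in the form proved in \cite{BP}, says that $M$ distinct points of a complex elliptic curve satisfy
$$
\sum_{i\ne j}\lambda(Q_i-Q_j)\ge-\frac M2\log M-\frac M{12}\log^+|j(E)|-\frac{16M}5 .
$$
Since $|\Delta|\max(1,|j(E)|)=\max(|\Delta|,|E_4|^3)$ is bounded in case (a), the first claim follows. Case (b) follows from $\lambda\ge0$. In case (c) we have $|\Delta|=|q|$. The sum of $B_2((i-j)s)$ over all pairs is nonnegative, so the sum over $i\ne j$ is at least $-M/6$. This gives $|\Phi_I|\le1$. Under the last hypothesis each term is at least $1/15$.
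\end{proof}

We now choose the sets $I$. The first family detects the cusps at which $N-2k$ has a given divisor.

\begin{lem}\label{lem: Bohr}
Let $100\le m\le N$. There is a set $I$ such that $\Phi_m=\Phi_I$ satisfies $|\Phi_m|\le C\sqrt m$ in case {\rm(a)}, and $|\Phi_m|^{750/m}\le|q|$ in case {\rm(c)} whenever $m$ divides $N-2k$.
\end{lem}

\begin{proof}
Consider the classes $i\in\Z/N\Z$ for which $im$ has a representative in $[0,m/10]$. Put $g=\gcd(m,N)$. This interval contains more than $m/10g$ multiples of $g$, and each of them arises from $g$ classes $i$. Hence the classes $2i$ take more than $m/20$ values. Let $I$ consist of $M=\lfloor m/20\rfloor+1$ of these values, so that $M-1\ge m/25$.

If $N-2k=mh$, then $0\le h\le N/m$. For $2i,2i'\in I$ we obtain
$$
\|(2i-2i')s\|=\Big\|\frac{(i-i')mh}N\Big\|\le\frac m{10}\cdot\frac hN\le\frac1{10}.
$$
Now apply Lemma~\ref{lem: Phi}.
\end{proof}

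One more set compensates for the complex zeros at which the derivative of $Z$ is small. Represent a complex zero by a triple with $\tau=\tau_0$ in the standard fundamental domain. Keeping $r$ and $s$ fixed, we vary it in the family
\begin{equation}\label{eq: arc}
\tau=\tau_0+\frac t{2\pi i},\qquad |t|\le\frac12 .
\end{equation}
These triples are normalized, and $D=d/dt$.

\begin{lem}\label{lem: arch}
There is an absolute constant $M_0$ with the following property. Let $N>2M_0$ and $\Phi_\infty=\Phi_{\{2,4,\dots,2M_0\}}$. For every complex zero of $Z$ we have, in the family (\ref{eq: arc}),
$$
|\Phi_\infty(t)|^{1/8}\le C|Y(0)|^2\quad\text{for }|t|\le\tfrac12,\qquad |Z(t)|\le C\quad\text{for }|t|\le c.
$$
\end{lem}

\begin{proof}
By (\ref{eq: expansion}), $Z=s-\frac12-z/(1-z)+O(|q|^{1/2})$. At the zero, $z/(1-z)$ is therefore bounded, so that $|1-z|\ge c$. A bound of this form persists for small $t$, which proves the second estimate. It also follows that $\frac12-s\le C|z|=Ce^{-2\pi s\im\tau_0}$. Hence
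$$
\|2s\|\le8s(\tfrac12-s)\le C/\im\tau_0 .
$$

Put $H=\im\tau_0+\log^+(1/\dist(2P,\Lambda))$, evaluated at $t=0$. By (\ref{eq: mult}) and (\ref{eq: neron}),
$$
-\log|Y(0)|=\lambda(2P)-4\lambda(P)-\tfrac14\log|\Delta|\le C_0H
$$
with an absolute constant $C_0$. In the family (\ref{eq: arc}), $\im\tau$ changes by a bounded amount and $\dist(2P,\Lambda)$ by a bounded factor. We also have $\|2js\|\le|j|\,\|2s\|$ and $\dist(2jP,\Lambda)\le|j|\dist(2P,\Lambda)$. So (\ref{eq: neron}) gives
$$
\lambda(2jP)\ge H/2-CM_0\qquad\text{for }0<|j|<M_0,\ |t|\le\tfrac12 .
$$
Thus $\log|\Phi_\infty(t)|\le C-(M_0-1)(H/2-CM_0)$, where $C$ does not depend on $M_0$. It suffices to fix $M_0\ge32C_0+1$.
\end{proof}

The last unit supplies the gain. Let $\pi:E\to E'=E/\langle P\rangle$ be the quotient map, and let $\omega'$ be the differential with $\pi^*\omega'=\omega$. Then $\Delta'=\Delta(E',\omega')$ is a unit of $\M$ of weight $12$.

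\begin{prop}\label{prop: gain}
We have $|\Delta'|\le CN^6$ in case {\rm(a)}, and $|\Delta'|\le1$ in cases {\rm(b)} and {\rm(c)}. If $Z=0$, then in cases {\rm(b)} and {\rm(c)}
\begin{equation}\label{eq: gain}
|\Delta'|^{1/12}\le b_\ell^C\,|N|_\ell .
\end{equation}
\end{prop}

\begin{proof}
The discriminant of a complex lattice times the sixth power of its covolume is bounded. The lattice of $E'$ has covolume $\im\tau/N$, which settles case (a).

In case (c), put $g=\gcd(k,N)$. The group $\langle P\rangle$ meets the units of $\C_\ell$ in $\mu_g$. So $E'$ is a Tate curve, $\pi$ is induced by the $g$-th power map, and $|\Delta'|^{1/12}\le|g|$. If $Z=0$, then $|g|=|N/2|$ by Lemma~\ref{lem: tate}.

In case (b), let $\omega_0'$ be a N\'eron differential of $E'$, and let $\hat\pi$ be the dual isogeny. Write $\pi^*\omega_0'=\delta\omega$ and $\hat\pi^*\omega=\hat\delta\omega_0'$. Then $\delta$ and $\hat\delta$ are integral, $\delta\hat\delta=N$, and $|\Delta'|=|\delta|^{12}\le1$. It remains to show that $|\hat\delta|\ge b_\ell^{-C}$ when $Z=0$ and $\ell\mid N$.

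The pull-back of $(P)-(O)$ by $\hat\pi$ is principal, since $\pi(P)=O$. As $P$ has exact order $N$, the cover $\hat\pi$ is therefore the Kummer cover $f^N=F_P$ over $E\setminus\{O,P\}$. Take a residue disc of $E$ that contains none of $O,P,-P$. Let $t$ be a coordinate that identifies it with the open unit disc. On this disc $|\omega/dt|=1$, $|x-X|\ge1$ and $|y+Y|\le b_\ell^C$. Since $Z=0$, equation (\ref{eq: Z}) shows that $dF_P/(NF_P)$ has Taylor coefficients bounded by $b_\ell^C$. Its primitive vanishing at $t=0$ is thus less than $b_\ell^{-1}$ on a disc $|t|<\rho$ with $\rho=b_\ell^{-C}$. The exponential of the primitive converges there, so $F_P$ has an analytic $N$-th root. Hence $\hat\pi$ has an analytic section $\sigma$ over $|t|<\rho$.

The image of $\sigma$ lies in one residue disc of $E'$. Indeed, otherwise the image of the connected Berkovich disc would contain the point corresponding to the special fiber of $E'$, and a rational curve would dominate that fiber. The Schwarz lemma now gives $|\sigma^*\omega_0'/dt|\le1/\rho$ at $t=0$. Since $\sigma^*\omega_0'=\omega/\hat\delta$, we conclude that $|\hat\delta|\ge\rho$.
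\end{proof}

The sum of $(\log m)/m$ over the prime powers $m=\ell^\nu$ with $\nu\ge2$ converges. Fix $L\ge100$ such that the sum of $750/m$ over those $m$ that exceed $L$ is at most $1/8$. From now on we assume that $N>2\max(L,M_0)$.

\begin{Def}
We put
\begin{equation}\label{eq: G}
G=(\Delta')^{1/24}\;\Delta^{\theta/12}\;\Phi_\infty^{1/8}\prod_m\Phi_m^{750/m},
\end{equation}
where $m$ runs over the prime powers $\ell^\nu$ with $\nu\ge2$ and $L<m\le N$. The number $\theta\ge1/4$ is chosen so that $G$ has weight one. We fix an integer $W\ge1$ with $G^W\in\M^\times$, and put $u=Z^W/G^W$.
\end{Def}

\begin{lem}\label{lem: finite}
The function $u:Y_1(N)\to\mathbb{A}^1$ is finite, and its set of zeros is $\Sigma_N$.
\end{lem}

\begin{proof}
It suffices to show that every cusp is a pole. By the formulas in the proof of Lemma~\ref{lem: tate}, the order of $Z$ in $q$ at a cusp is $0$ if $s<1/2$, and $1/2$ if $s=1/2$. On Tate curves we have $|G|\le|q|^{\theta/12}$, so $G$ has positive order at every cusp. If $s=1/2$, then every $m$ divides $N-2k=0$. The product in (\ref{eq: G}) is not empty, since there is a power of $2$ in $(L,2L]$. So $G$ has order at least $1$ there, by Lemma~\ref{lem: Bohr}.
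\end{proof}

\section{Local estimates of the residues}\label{sect: local}

\begin{thm}\label{thm: local}
Let $\Sigma'$ be a Galois stable subset of $\Sigma_N$, and $\eta$ a regular $1$-form on $Y_1(N)$. Then $\limsup_n|a_n(\eta)|_v^{1/Wn}\le\gamma_v$ for every place $v$, where
$$
\gamma_\infty=CN^{1/4},\qquad
\gamma_\ell=\begin{cases}L^2\,b_\ell^C\,|N|_\ell^{1/2}&\text{if }\ell\le L,\\
b_\ell^C\,|N|_\ell^{1/2}&\text{if }\ell>L.\end{cases}
$$
\end{thm}

\begin{proof}
Embed $\Qb$ in $\C$ or $\C_\ell$. For a zero $\xi$, put
$$
\gamma(\xi)=\limsup_{n\to\infty}|\Res_\xi\eta u^{-n}|^{1/Wn}.
$$
Suppose that we have an analytic family of triples on a disc $|t|\le\rho$, passing through $\xi$ at $t=0$, along which $Z$ has a simple zero at $t=0$ and no other zero. Then $t$ is a local parameter at $\xi$, and Cauchy's inequality gives
\begin{equation}\label{eq: cauchy}
\gamma(\xi)\le\max_{|t|=\rho}|G(t)/Z(t)| .
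\end{equation}
At a finite place $|G(t)|$ is constant, because $G^W$ has no zeros on the disc. Moreover, Lemma~\ref{lem: Phi} and Proposition~\ref{prop: gain} show that
\begin{equation}\label{eq: Gfinite}
|G(\xi)|\le b_\ell^C\,|N|_\ell^{1/2}
\end{equation}
for a normalized triple representing $\xi$. If the triple is of kind (c), we denote by $\nu$ the $\ell$-adic valuation of $N-2k$. By Lemma~\ref{lem: tate}, $\nu$ is finite and exceeds the valuation of $2N$.

In the first four cases below we prove that $\gamma(\xi)\le\gamma_v$. In the fifth we estimate the sum of the residues over a group of zeros.

\begin{Case}
\emph{The complex place.} Use the family (\ref{eq: arc}). By Lemma~\ref{lem: arch} and (\ref{eq: ode}), $Y(0)$ is bounded and $Z(t)=-Y(0)t/2+O(t^2)$ on a disc of fixed radius. Take $\rho=c|Y(0)|$ with $c$ small. Then $Z$ has no other zero in $|t|\le\rho$, and $|Z|\ge\rho|Y(0)|/4$ on the boundary. By Lemmas~\ref{lem: Bohr} and \ref{lem: arch} and Proposition~\ref{prop: gain},
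$$
|G(t)|\le CN^{1/4}|Y(0)|^2\prod_m(C\sqrt m)^{750/m}\le CN^{1/4}|Y(0)|^2 .
$$
Hence $\gamma(\xi)\le CN^{1/4}$.
\end{Case}

\begin{Case}
\emph{Good reduction, with $\ell\nmid6N$.} Over $\Z[1/6N]$ the curve $Y_1(N)$ is smooth, and $Z$ is a section of the Hodge line bundle. The Kodaira--Spencer map identifies the square of this bundle with the cotangent bundle, and on the Tate curve it sends $\omega^2$ to $dq/q$ \cite[10.13]{KM}. By (\ref{eq: ode}), it identifies the derivative of $Z$ at $\xi$ with $-Y/2$. This is a unit, by (\ref{eq: XY}).

Identify the residue disc of $\xi$ with $|t|<1$, so that $\xi$ is $t=0$, and trivialize the Hodge bundle integrally. Then $|Z(t)|=|t|$ and $|G|\le1$. Letting $\rho\to1$ gives $\gamma(\xi)\le1\le\gamma_\ell$.
\end{Case}

\begin{Case}
\emph{Good reduction, with $\ell\mid6N$.} Extend evaluation at the normalized triple to $\M[E_2]$ by giving $E_2$ the value $0$. Then
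$$
f\longmapsto f(t)=\sum_{n\ge0}(D^nf)(\xi)\,\frac{t^n}{n!}
$$
is a ring homomorphism, so it defines a formal family of triples through $\xi$. Let $f$ be one of the six variables in (\ref{eq: ode}). Then $D^nf$ is a polynomial in these variables of degree at most $2n+1$, with coefficients in $72^{-n}\Z$. By (\ref{eq: XY}), the coefficient of $t^n$ in $f(t)$ is at most $b_\ell^{C(n+1)}$. Also $|\Delta(0)|=1$ and $|Z'(0)|=|Y/2|\ge b_\ell^{-1}$.

It follows that there is a radius $\rho\ge b_\ell^{-C}$ such that on $|t|\le\rho$ all six series converge, $|\Delta(t)|=1$, and $|Z(t)|=|Z'(0)t|$. The family is analytic on this disc, since $X,Y,E_4,E_6,\Delta^{-1}$ generate $\M$. Now (\ref{eq: cauchy}) and (\ref{eq: Gfinite}) give $\gamma(\xi)\le b_\ell^C|N|_\ell^{1/2}$.
\end{Case}

\begin{Case}
\emph{A Tate curve, with $\nu\ge2$.} Put $\alpha=s-\frac12$. By Lemma~\ref{lem: tate},
$$
|\alpha|=|z|,\qquad |s|=|\tfrac12|\ge1,\qquad \max(\ell^{-\nu},|q|^{1/2})\le|\alpha|\le\ell^{-1}.
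$$
Use the family $(qe^t,ze^{st})$, which is analytic for $|st|<\ell^{-1/(\ell-1)}$. The series (\ref{eq: expansion}) is $\alpha-z$ plus an integral combination of monomials $z^iq^j$ that are smaller than $z$ in absolute value. In the family, each monomial is multiplied by $e^{(is+j)t}$, and $|e^{(is+j)t}-1|\le|st|$. Therefore $|Z(t)|=|Z(t)-Z(0)|=|\alpha|\,|st|$. Letting $\rho$ tend to the radius of the disc, we get
$$
\gamma(\xi)\le\ell^{1/(\ell-1)}|G(\xi)|/|\alpha|\le|G(\xi)|/|\alpha|^2 .
$$
If $\ell^\nu\le L$, then $\ell\le L$ and $|\alpha|^{-2}\le L^2$, so (\ref{eq: Gfinite}) gives $\gamma(\xi)\le\gamma_\ell$. If $\ell^\nu>L$, then $m=\ell^\nu$ occurs in (\ref{eq: G}), because it divides the positive integer $N-2k\le N$. By Lemma~\ref{lem: Bohr}, the bound (\ref{eq: Gfinite}) then improves by the factor $|q|\le|\alpha|^2$. Again $\gamma(\xi)\le\gamma_\ell$.
\end{Case}

\begin{Case}
\emph{A Tate curve, with $\nu=1$.} Now $\ell\nmid2N$, so $K=\Q_\ell(\mu_N)$ is unramified over $\Q_\ell$. Write $k/N=k'/N'$ in lowest terms. For a suitable $\zeta\in\mu_N$, the point $\xi$ belongs to the family
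$$
q=t^{N'},\qquad z=\zeta t^{k'},\qquad 0<|t|<1,
$$
which is defined over $K$. Distinct values of $t$ give distinct points of $Y_1(N)$. Indeed, since $0<s<1/2$, the point determines $q$ and $z$, and these determine $t$. By (\ref{eq: expansion}),
$$
Z(t)=s-\tfrac12-\zeta t^{k'}+\text{higher powers of }t,
$$
with integral coefficients in $K$. The constant term has valuation $1$. So the Weierstrass polynomial of $Z(t)$ is an Eisenstein polynomial of degree $k'$ over $K$ (cf.\ \cite[Section~6]{Zapponi}). Its roots are simple, and their images form exactly one orbit $\Omega$ of $\Gal(\overline{K}/K)$ in $\Sigma_N$. If $\xi\in\Sigma'$, then $\Omega\subset\Sigma'$.

For large $n$ the form $\eta u^{-n}$ has no pole at $t=0$, by Lemma~\ref{lem: finite}. The sum of its residues over $\Omega$ is then the coefficient of $dt/t$ in its Laurent expansion on the circle $|t|=\rho$, for any $\rho<1$ close enough to $1$. On that circle $|Z|=\rho^{k'}$ and $|G|\le1$. Letting $\rho\to1$, we obtain
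$$
\limsup_{n\to\infty}\Big|\sum_{\xi'\in\Omega}\Res_{\xi'}\eta u^{-n}\Big|^{1/Wn}\le1\le\gamma_\ell .
$$
\end{Case}

At each place, $a_n(\eta)$ is a sum of a fixed number of terms of the kinds just estimated. This proves the theorem.
\end{proof}

\section{Galois orbits of ribbon graphs}\label{sect: orbits}

\begin{thm}\label{thm: eis}
There is an absolute constant $N_0$ such that, for every $N\ge N_0$, the group $\Gal(\Qb/\Q)$ acts transitively on the zeros of the Eisenstein series $Z$ on $Y_1(N)$.
\end{thm}

\begin{proof}
The numbers $\gamma_v$ of Theorem~\ref{thm: local} are equal to $1$ for almost all $v$. We have $\prod_\ell|N|_\ell=1/N$, and
$$
\sum_\ell\log b_\ell=\sum_{\ell\mid6N}\frac{\log\ell}{\ell-1}=O(\log\log N).
$$
Hence
$$
\prod_v\gamma_v\le C\,N^{1/4}\,N^{-1/2}(\log N)^C,
$$
which is less than $1$ for large $N$. By Lemma~\ref{lem: finite} we may apply Theorem~\ref{thm: conn}, with $\kappa_v=\gamma_v^W$. It shows that $\Sigma_N$ has no proper nonempty Galois stable subset.
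\end{proof}

In the terminology of \cite{Zapponi}, the theorem says that all Lam\'e curves of order $N\geq N_0$ are conjugate.

We return to ribbon graphs, and assume that $N_0\ge5$. Let $\varphi$ be Euler's function, and put $J(d)=d^2\prod_{p\mid d}(1-p^{-2})$.

\begin{thm}\label{thm: main}
Let $d\ge N_0$. The Galois orbits of primitive metric ribbon graphs of size $d$, of genus one and with one boundary component, are the following.
\begin{enumerate}
\item The figure eights form one orbit.
\item If $d$ is even, the theta graphs form one orbit, with $J(d)/6-\varphi(d)/2$ elements.
\item If $d$ is odd, the theta graphs form two orbits. One consists of the $J(d)/24$ graphs with three odd lengths. The other consists of the $J(d)/8-\varphi(d)/2$ graphs with one odd length.
\end{enumerate}
The orbit of a multiple $e\Gamma$ consists of the multiples $e\Gamma'$ of the conjugates $\Gamma'$ of $\Gamma$. Statements {\rm(2)} and {\rm(3)} also hold for the primitive plane trees with three leaves and $d$ edges.
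\end{thm}

\begin{proof}
By Proposition~\ref{prop: graphs}, only the statements about primitive tripods remain to be proved. Proposition~\ref{prop: trees} and Theorem~\ref{thm: eis} show that these form at most one orbit if $d$ is even, and at most two if $d$ is odd. For odd $d$, the tripods $T(1,1,d-2)$ and $T(1,2,d-3)$ have three odd lengths and one odd length, respectively. This number is a Galois invariant, so it separates the two orbits.

There are $(d^2-3d+2)/2$ triples of positive integers with sum $d$. If $d$ is odd, then $(d^2-1)/8$ of them have three odd entries. By M\"obius inversion, the corresponding numbers of primitive triples are $(J(d)-3\varphi(d))/2$ and $J(d)/8$. Cyclic permutation acts freely on primitive triples when $d>3$, so we divide by $3$.
\end{proof}

\begin{cor}
Let $\Gamma$ be a primitive theta graph of size $d\ge N_0$. The degree over $\Q$ of the $j$-invariant of $C(\Gamma)$ is the size of the orbit given in Theorem~\ref{thm: main}. As $d\to\infty$, the points $(a/d,b/d,c/d)$ for which $\Theta(a,b,c)$ is conjugate to $\Gamma$ become equidistributed in the simplex with respect to Lebesgue measure.
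\end{cor}

\begin{proof}
By Strebel's theorem \cite[Theorem~5.1]{MP}, distinct graphs with the same perimeter give distinct points of $\mathfrak{M}_{1,1}$. So the conjugates of $\Gamma$ have distinct $j$-invariants, and these are the conjugates of the $j$-invariant of $C(\Gamma)$.

Consider a polygon in the simplex, of normalized area $\mu$. The number of triples with sum $d$ that project into it is $\mu d^2/2+O(d)$. For odd $d$, the number of those with three odd entries is $\mu d^2/8+O(d)$. After M\"obius inversion these counts become $\mu J(d)/2+O(d\log d)$ and $\mu J(d)/8+O(d\log d)$. Since $J(d)\ge d^2/2$, the equidistribution follows.
\end{proof}

The constant $N_0$ is effective, but we have not computed it, and the finitely many smaller sizes are not covered by Theorem~\ref{thm: main}. Nor have we determined the Galois groups of the orbits. For other cells of the ribbon graph complex, Theorem~\ref{thm: conn} suggests a way to proceed, but the local estimates we have proved are specific to $\mathfrak{M}_{1,1}$. In this first case the answer to Grothendieck's question is as simple as the drawings themselves: for large graphs, there are no Galois invariants beyond those that can be read off the edge lengths.

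\begin{thebibliography}{99}

\bibitem{BP}
M.~Baker and C.~Petsche, \emph{Global discrepancy and small points on elliptic curves}, Int. Math. Res. Not. (2005), no.~61; arXiv:math/0507228.

\bibitem{Bost}
J.-B.~Bost, \emph{Potential theory and Lefschetz theorems for arithmetic surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999), 241--312.

\bibitem{CKLW}
Z.~Chen, T.-J.~Kuo, C.-S.~Lin and C.-L.~Wang, \emph{Green function, Painlev\'e VI equation, and Eisenstein series of weight one}, J. Differential Geom. \textbf{108} (2018), 185--241.

\bibitem{Dahmen}
S.~Dahmen, \emph{Counting integral Lam\'e equations by means of dessins d'enfants}, Trans. Amer. Math. Soc. \textbf{359} (2007), 909--922.

\bibitem{Harbater}
D.~Harbater, \emph{Galois covers of an arithmetic surface}, Amer. J. Math. \textbf{110} (1988), 849--885.

\bibitem{HS}
M.~Hindry and J.~H.~Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. \textbf{93} (1988), 419--450.

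\bibitem{Ihara}
Y.~Ihara, \emph{Horizontal divisors on arithmetic surfaces associated with Belyi uniformizations}, in The Grothendieck Theory of Dessins d'Enfants, London Math. Soc. Lecture Note Ser. 200, 1994, 245--254.

\bibitem{KM}
N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem{LZ}
R.~Li\c{t}canu and L.~Zapponi, \emph{Properties of Lam\'e operators with finite monodromy}, S\'eminaires et Congr\`es \textbf{13} (2006), 235--252.

\bibitem{MP}
M.~Mulase and M.~Penkava, \emph{Ribbon graphs, quadratic differentials on Riemann surfaces, and algebraic curves defined over $\Qb$}, Asian J. Math. \textbf{2} (1998); arXiv:math-ph/9811024.

\bibitem{Pakovich}
F.~Pakovich, \emph{Combinatoire des arbres planaires et arithm\'etique des courbes hyperelliptiques}, Ann. Inst. Fourier \textbf{48} (1998), no.~2.

\bibitem{Silverman1}
J.~H.~Silverman, \emph{The arithmetic of elliptic curves}, Springer-Verlag, 1986.

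\bibitem{Silverman2}
J.~H.~Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Springer-Verlag, 1994.

\bibitem{Zapponi}
L.~Zapponi, \emph{Lam\'e curves with bad reduction}, arXiv:math/0611429.

\end{thebibliography}

\end{document}
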